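\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\env}{env}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\upharpoonright}
\newcommand{\pf}[1]{\medskip\noindent Proof of #1:}

\begin{document}

\title{Full Independent Sets and Ulam's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle Ulam's problem for countably many real-valued measures: if together they measure every subset of a set, then one of them alone measures every subset of some non-null subspace. We also show that every graph of countable coloring number on a set of reals has an independent set of full outer measure. This holds for all $\sigma$-finite measures vanishing on points if and only if there is no real-valued measurable cardinal.
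\end{abstract}

\section{Introduction}

Ulam asked whether countably many countably additive measures, each nonzero and vanishing on points, can between them measure every subset of a given set (see \cite{Er}). Alaoglu and Erd\H{o}s \cite{Er} showed that two-valued measures cannot do this on a set smaller than the first weakly inaccessible cardinal. Prikry \cite{Pr} and Grzegorek \cite{Gr} treated real-valued measures under additional set-theoretic hypotheses. Gitik and Shelah \cite{GS1} proved in ZFC that two-valued measures cannot do it on the reals. On a real-valued measurable cardinal a single measure suffices, so the question for real-valued measures is whether this is the only way. We know of no earlier answer.

The method of Gitik and Shelah is to show that forcing with a $\sigma$-ideal cannot be one of several simple forcings. It is also behind a series of theorems on Lebesgue outer measure. They used it to shrink countably many sets of reals to disjoint sets of the same outer measures \cite{GS2}. Kumar \cite{K1} deduced that rational distances can be removed from a set of reals without loss of outer measure, the one-dimensional case of a problem of Komj\'ath \cite{Ko}. Kumar and Shelah \cite{KS} extended this to all graphs with countable components. Komj\'ath then asked whether it extends to graphs of countable coloring number \cite[Question 1.2]{K2}, that is, to graphs whose vertices can be well ordered so that each has finitely many earlier neighbors. Kumar \cite{K2} proved the category analogue for finite coloring number. The measure results above use the smallness of the Lebesgue measure algebra; see \cite[Chapter 54]{Fr} for an account.

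Here we answer both Ulam's question and Komj\'ath's question on coloring number. Theorem \ref{main} gives independent sets of full outer measure in graphs of countable coloring number. It holds in ZFC for Lebesgue measure, and for every measure vanishing on points if there is no real-valued measurable cardinal. Theorem \ref{ulam} says that disjoint refinements exist for arbitrary measures, unless one of them measures all subsets of a non-null subspace. It follows that countably many measures suffice in Ulam's problem only when one does. Theorem \ref{main} applies to rational distances in the plane. It does not apply in higher dimensions, where the coloring number is uncountable.

The main step is Theorem \ref{core}, which replaces the Cohen $\times$ Random theorem of \cite{GS2} and puts no restriction on the measure algebra. Several ideas in its proof are borrowed. The tree in Claim \ref{cohen} is an approximate version of the full trees of \cite{GS1,K1}, and Claim \ref{split} is in the spirit of Fremlin and Todorcevic \cite{FT}. Claim \ref{bound} is known for real-valued measurable cardinals \cite{Fr}. Composing a Cohen real with an unbounded family, as in Claim \ref{small}, is a device of Cicho\'n and Pawlikowski \cite{CP}.

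\section{A theorem on forcing with ideals}

Measures are countably additive and $\sigma$-finite, and their domains are arbitrary $\sigma$-algebras. A set is null if its outer measure is zero. We write $\env(A)$ for a measurable envelope of $A$, and $\ker(A)$ for a measurable subset of $A$ that almost contains every other one. A set $B\subseteq A$ is \emph{full} in $A$ if $\env(B)=\env(A)$ almost everywhere. None of this changes when we pass to an equivalent measure. So from now on measures are finite, and fullness means equality of outer measures. Recall that $\env$ commutes with countable unions, and that $\mu^*(A\cap E)=\mu(\env(A)\cap E)$ for measurable $E$. The \emph{essential union} of a family of measurable sets is a countable subunion that almost contains every member.

Each subset $A$ of a measure space carries the subspace measure $E\cap A\mapsto\mu^*(E\cap A)$. The \emph{sum} of countably many sets $A_n$ is the disjoint union of these subspaces, the $n$th one weighted by $2^{-n}$. A measure is \emph{separable} if its measure algebra is a separable metric space. Separability passes to subspaces and sums. A measure is \emph{total on $A$} if every subset of $A$ is measurable for the completion of the subspace measure. We count measurable cardinals as real-valued measurable. Thus $Z$ carries a nonzero measure defined on $\cP(Z)$ and vanishing on points iff there is a real-valued measurable cardinal $\leq|Z|$.

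Ideals are proper, and sets outside an ideal are called \emph{positive}. An ideal on a regular uncountable $\kappa$ is \emph{normal} if it is $\kappa$-complete, contains the singletons, and every regressive function on a positive set is constant on a positive set. We quote two facts; see also \cite[Chapter 54]{Fr}.

\begin{fact}\label{facts}
Let $J$ be a $\sigma$-ideal on a set $Z$.
\begin{enumerate}
\item[(1)] (Gitik and Shelah \cite{GS1}) If $\cP(Z)/J$ is atomless, then it has no countable dense subset and it is not a separable measure algebra.
\item[(2)] (Solovay \cite{So}) If $J$ contains the singletons and $\cP(Z)/J$ is ccc, then there are a positive $Z'\subseteq Z$, a regular uncountable $\kappa\leq|Z|$ and $\pi:Z'\to\kappa$ such that $\{S\subseteq\kappa:\pi^{-1}[S]\in J\}$ is a normal ideal on $\kappa$.
\end{enumerate}
\end{fact}

\begin{defn}
Let $(X,\mu)$ be a measure space and $F=\langle F_x:x\in X\rangle$ a family of finite subsets of a set $Z$. For $S\subseteq Z$ put $\widehat S=\{x\in X:F_x\cap S\neq\emptyset\}$.
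\begin{itemize}
\item $F$ \emph{detects} a $\sigma$-ideal $J$ on $Z$ if $\widehat S$ is null for every $S\in J$, and has nonzero inner measure for every $S\notin J$.
\item A \emph{selector} is a function $f$ on a non-null subset of $X$ such that $f(x)\in F_x$ for every $x$ in its domain.
\item A selector $f$ is \emph{tame} if $\mu^*(f^{-1}[S_n])\to0$ for every decreasing sequence of sets $S_n\subseteq Z$ with empty intersection.
\end{itemize}
\end{defn}

If $F$ detects $J$, then $\cP(Z)/J$ is ccc. Indeed, disjoint positive sets $S$ give a point-finite family of non-null measurable sets $\ker(\widehat S)$, and such a family is countable. Also, the restriction of a tame selector to a non-null set is tame.

The next theorem is what we use in Section 3.

\begin{thm}\label{avoid}
Let $X,\mu,Z,F$ be as above, and assume one of the following:
\begin{enumerate}
\item[(a)] there is no real-valued measurable cardinal $\leq|Z|$;
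\item[(b)] $|Z|\leq\fc$ and $\mu$ is separable;
\item[(c)] each $F_x$ has at most one element, and there is no tame selector.
\end{enumerate}
Let $J$ be a $\sigma$-ideal on $Z$ containing the singletons, and let $\cA$ be a countable family of subsets of $X$. Then there is an $S\notin J$ such that $A\setminus\widehat S$ is full in $A$ for every $A\in\cA$.
\end{thm}

We derive it from the following.

\begin{thm}\label{core}
Suppose $F$ detects $J$, and either
\begin{enumerate}
\item[(i)] each $F_x$ has at most one element, or
\item[(ii)] $Z$ is a regular uncountable cardinal and $J$ is normal.
\end{enumerate}
Then there is a tame selector.
\end{thm}

\pf{Theorem \ref{avoid} from Theorem \ref{core}} Suppose there is no such $S$.

First assume (c), and replace $X$ by the sum of the members of $\cA$. There is still no tame selector, and now $\widehat S$ has nonzero inner measure for every $S\notin J$. Since $J$ is a $\sigma$-ideal, we can choose $N_0\in J$ maximizing $\mu^*(\widehat{N_0})$. Let $X'=X\setminus\env(\widehat{N_0})$. Then $X'\cap\widehat N$ is null for all $N\in J$. If $S\notin J$, then $\ker(\widehat{S\setminus N_0})$ is non-null and disjoint from $\widehat{N_0}$, so it is almost contained in $X'$. Hence $F\res X'$ detects $J$, contrary to Theorem \ref{core}(i).

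Now assume (a) or (b). Suppose $|F_x|\leq k$ for all $x$ in a set $A$. Then there are $N_A\in J$ and a finite partition of $A$ such that, for each piece $B$,
\[
B\setminus\widehat N\text{ is full in }B\text{ whenever }N\in J\text{ and }N\cap N_A=\emptyset.
\]
This follows by induction on $k$, the case $k=0$ being trivial. Choose $N_0\in J$ minimizing $\mu^*(A\setminus\widehat{N_0})$, and take $A\setminus\widehat{N_0}$ as one piece. Apply the induction hypothesis to $A\cap\widehat{N_0}$ and the sets $F_x\setminus N_0$, and let $N_A$ be the union of $N_0$ and the resulting member of $J$.

Cut each member of $\cA$ according to the size of $F_x$, and apply this to every part. Delete the countably many sets $N_A$ from $Z$ and from each $F_x$, and replace $X$ by the sum of all the pieces. Now $\widehat S$ has inner measure zero exactly when $S\in J$. The sets $\widehat N$, $N\in J$, are closed under countable unions. So $\mu$ extends to a measure, with the same measure algebra, for which they are all null. We call it $\mu$ again. Then $F$ detects $J$.

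Take $Z',\kappa,\pi$ from Fact \ref{facts}(2). The family $\langle\pi[F_x\cap Z']:x\in X\rangle$ detects a normal ideal on $\kappa$. By Theorem \ref{core}(ii) it has a tame selector $f:A\to\kappa$. Put $\nu(S)=\mu^*(f^{-1}[S])$ for $S\subseteq\kappa$. This vanishes on the normal ideal, and in particular on points. Extend the subspace measure on $A$ to a finitely additive measure on $\cP(A)$, and let $\rho$ be its image under $f$. Then $\rho\leq\nu$ and $\rho(\kappa)=\mu^*(A)>0$. By tameness $\rho$ is countably additive. This contradicts (a).

Under (b) we have $\kappa\leq\fc$, so $\rho$ is atomless. Remove a maximal disjoint family of $\rho$-null sets that are not $\nu$-null. This family is countable, so what remains is a $\rho$-conull set on which $\rho$ and $\nu$ have the same null sets. By Fact \ref{facts}(1) and Maharam's theorem, it has a subset $Z_1$ with $\rho(Z_1)>0$ whose measure algebra is homogeneous of uncountable type.

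Fix $n\geq1$, and take stochastically independent sets $S_\xi\subseteq Z_1$, $\xi<\omega_1$, of relative measure $2^{-n}$. Write $e(S)=\env(f^{-1}[S])$. By separability there are $\xi$ and distinct $\xi_l$ with $\mu(e(S_\xi)\bigtriangleup e(S_{\xi_l}))<2^{-l}$. For every $L$, the union $\bigcup_{l\geq L}S_{\xi_l}$ is almost all of $Z_1$. So $\mu(e(Z_1)\setminus e(S_\xi))\leq2^{1-L}$ for all $L$. Thus for each $n\geq1$ there is an $S^n\subseteq Z_1$ with $\rho(S^n)=2^{-n}\rho(Z_1)$ and $\nu(S^n)=\nu(Z_1)$. The sets $\bigcup_{l\geq n}S^l$ decrease to a $\rho$-null, hence $\nu$-null, set. Removing that set from each of them contradicts tameness. \qed

\pf{Theorem \ref{core}} Suppose there is no tame selector. We show that $\cP(Z)/J$ is atomless and has a countable dense subset, contrary to Fact \ref{facts}(1).

Replace $X$ by the sum of the sets $X_k=\{x:|F_x|=k\}$, $k\geq1$. This preserves our assumptions and makes each $X_k$ measurable. Put $m(S)=\mu(\ker(\widehat S))$, so that $m(S)>0$ iff $S$ is positive. Since each $F_x$ is finite, a point lying in infinitely many $\widehat{S_n}$ lies in $\widehat S$, where $S=\limsup S_n$. Hence
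\begin{equation}\label{limsup}
\text{if $m(S_n)\geq\eps$ for all $n$, then $m(\limsup S_n)\geq\eps$.}
\end{equation}

\begin{claim}\label{split}
For every finite family $\cA$ of subsets of $X$ and every $\eps>0$ there is an $S\subseteq Z$ such that, for all $A\in\cA$, both $\{x\in A:F_x\subseteq S\}$ and $A\setminus\widehat S$ have outer measure greater than $\mu^*(A)-\eps$.
\end{claim}

\pf{Claim \ref{split}} First let $f$ be a function on some $A\subseteq X$ with $f(x)\in F_x$. For $g:Z\to\omega$ put
\[
E_g=\bigcap_n\env\{x\in A:g(f(x))\geq n\},
\]
and let $E$ be the essential union of the sets $E_g$. If $A\setminus E$ were non-null, some sequence $\langle S_n\rangle$ would show that $f\res(A\setminus E)$ is not tame. Then $g(z)=|\{n:z\in S_n\}|$ would give $\mu(E_g\setminus E)>0$. So $E$ almost contains $\env(A)$.

Since $E_{\max(g,g')}$ almost contains $E_g\cup E_{g'}$, for each $\delta>0$ there is a $g$ with $\mu(E_g)>\mu^*(A)-\delta$. Let $T=\{z:g(z)\geq n\}$. For any $B\subseteq X$, the sets $B\setminus\widehat T$ increase to $B$ as $n\to\infty$. So, given finitely many sets $B$, we can choose $T$ with
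\begin{equation}\label{step}
\mu^*(f^{-1}[T])>\mu^*(A)-\delta\quad\text{and}\quad\mu^*(B\setminus\widehat T)>\mu^*(B)-\delta\text{ for each }B.
\end{equation}

Now, at a cost of less than $\eps/2$, we may assume that for some $K$ we have $F_x=\{f_1(x),\dots,f_K(x)\}$ on $\bigcup\cA$, with repetitions allowed. Start with two copies $A',A''$ of each $A\in\cA$. For each pair $(A,j)$ in turn, apply \eqref{step} to $f_j\res A'$ and the sets $B''$, $B\in\cA$. Then replace $A'$ by $A'\cap f_j^{-1}[T]$ and each $B''$ by $B''\setminus\widehat T$. If $\delta$ is small enough, the union $S$ of the finitely many sets $T$ is as required. \qed

\begin{claim}\label{cohen}
There is a map $z\mapsto c_z$ from $Z$ to $\omega^\omega$ under which the preimage of every meager set is in $J$.
\end{claim}

\pf{Claim \ref{cohen}} Since $\omega^\omega$ is homeomorphic to a comeager subset of $2^\omega$, it is enough to find such a map into $2^\omega$. Suppose $c_z\res n$ is defined for all $z$. For nonempty $\Sigma\subseteq2^n$ let
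\[
A_\Sigma=\{x:\{c_z\res n:z\in F_x\}=\Sigma\}.
\]
Apply Claim \ref{split} to these sets, and put $c_z(n)=1$ iff $z\in S$. Write $\Sigma\tau=\{\sigma^\frown\tau:\sigma\in\Sigma\}$. Taking $\eps$ small, we arrange that
\[
D_n=\bigcup\{\env(A_\Sigma)\setminus\env(A_{\Sigma t}):\emptyset\neq\Sigma\subseteq2^n,\ t<2\}
\]
has measure at most $2^{-n}$.

Let $N\subseteq2^\omega$ be nowhere dense and let $S$ be its preimage. Suppose $E=\ker(\widehat S)$ is non-null. Choose $n$ and $\Sigma\subseteq2^n$ so that $E'=(E\cap\env(A_\Sigma))\setminus\bigcup_{l\geq n}D_l$ is non-null. For every finite binary sequence $\tau$ we have $E'\subseteq\env(A_{\Sigma\tau})$, so $A_{\Sigma\tau}$ meets $E$. But we can choose $\tau$ so that no member of $\Sigma\tau$ has an extension in $N$, and then $A_{\Sigma\tau}$ is disjoint from $\widehat S$. So $E$ is null and $S\in J$. \qed

\medskip
It follows that $J$ contains the singletons. Also $\cP(Z)/J$ is atomless, since $c_z$ would be constant modulo $J$ on an atom. Let $\kappa$ be the least size of a subfamily of $J$ with positive union. It is regular and uncountable, and in case (ii) it equals $Z$. As usual, $<^*$ is eventual domination on $\omega^\omega$ and $\fb$ is the least size of a $<^*$-unbounded family.

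\begin{claim}\label{bound}
$\fb<\kappa$.
\end{claim}

\pf{Claim \ref{bound}} Otherwise there is a $<^*$-increasing sequence $\langle h_\xi:\xi<\kappa\rangle$. Fix a positive set $Z'$ and a map $\pi:Z'\to\kappa$ whose fibers are in $J$. Let $S_{n,t}=\{z\in Z':h_{\pi(z)}(n)\geq t\}$. For rational $\eps$ with $0<\eps\leq m(Z')$, let $t_\eps(n)$ be the largest $t$ with $m(S_{n,t})\geq\eps$. It exists by \eqref{limsup}.

Fix $\xi<\kappa$. The set of $z\in Z'$ with $\pi(z)\leq\xi$ is in $J$. So for some $n_0$ the set
\[
\{z\in Z':h_\xi(n)<h_{\pi(z)}(n)\text{ for all }n\geq n_0\}
\]
is positive. Hence $h_\xi<^*t_\eps$ for some $\eps$. One $\eps$ works for cofinally many $\xi$, and therefore for all $\xi$. But by \eqref{limsup} some $z$ lies in infinitely many of the sets $S_{n,t_\eps(n)}$, and then $h_{\pi(z)}\not<^*t_\eps$. \qed

\medskip
For $x\in X_k$ let $u_x\in Z^k$ list $F_x$, in increasing order in case (ii). Define the Fubini powers of $J$ by $J^1=J$ and
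\[
W\in J^{k+1}\iff\{u\in Z^k:W_u\notin J\}\in J^k,
\]
where $W_u=\{z:u^\frown z\in W\}$. In case (i) we consider only $k=1$. We need three properties.
\begin{enumerate}
\item[(F1)] $J^k$ is $\kappa$-complete and $\cP(Z^k)/J^k$ is ccc.
\item[(F2)] If $W\in J^k$, then $\{x\in X_k:u_x\in W\}$ is null.
\item[(F3)] If $N\subseteq(\omega^\omega)^k$ is meager, then $\{u\in Z^k:(c_{u(1)},\dots,c_{u(k)})\in N\}\in J^k$.
\end{enumerate}
These hold for $k=1$, and follow by induction in case (ii). In (F1), completeness is clear. Given disjoint sets $W^\alpha\subseteq Z^{k+1}$, $\alpha<\omega_1$, each $u\in Z^k$ has a bound $\beta(u)<\omega_1$ on the $\alpha$ with $W^\alpha_u\notin J$. As $J^k$ is ccc and $\kappa>\fb\geq\omega_1$, the function $\beta$ is bounded modulo $J^k$. So $W^\alpha\in J^{k+1}$ for large $\alpha$. For (F2), it suffices to find $N\in J$ containing an entry of each increasing tuple in $W$. Given $W\in J^{k+1}$, take such an $N$ for $W'=\{u:W_u\notin J\}$. Add to it all $z$ such that $z\in W_u$ for some $u\notin W'$ with entries below $z$. By normality the result is in $J$. Finally, (F3) follows from the Kuratowski--Ulam theorem.

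\begin{claim}\label{small}
There is a $\cY\subseteq\omega^\omega$ of size at most $\fb$ such that every member of $\omega^\omega$ agrees infinitely often with some member of $\cY$.
\end{claim}

\pf{Claim \ref{small}} Suppose not. Let $\langle g_\alpha:\alpha<\fb\rangle$ be $<^*$-increasing and unbounded. For each $z\in Z$ choose $e_z\in\omega^\omega$ eventually different from every $c_z\circ g_\alpha$, $\alpha<\fb$. For each $\alpha$ the sets
\[
P_{\alpha,n_0}=\{z:e_z(n)\neq c_z(g_\alpha(n))\text{ for all }n\geq n_0\},\qquad n_0<\omega,
\]
cover $Z$, so one of them is positive. Since $\fb$ is regular and uncountable, there are $n_0$ and $\eps>0$ such that $m(P_{\alpha,n_0})\geq\eps$ for cofinally many $\alpha$. The corresponding $g_\alpha$ form an unbounded family. So for some $n\geq n_0$, the set $L$ of their values at $n$ is infinite. Fix this $n$. For $l\in L$ the set
\[
S_l=\{z:e_z(n)\neq c_z(l)\}
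\]
has $m(S_l)\geq\eps$.

The set $\limsup_{l\in L}\ker(\widehat{S_l})$ has measure at least $\eps$. Choose successive finite sets $I_s\subseteq L$ such that $\bigcup_{l\in I_s}\ker(\widehat{S_l})$ covers it up to measure $2^{-s-2}\eps$. Then
\[
E=\bigcap_s\bigcup_{l\in I_s}\ker(\widehat{S_l})
\]
is non-null. Fix $k$ with $E\cap X_k$ non-null. Comeager many $(y_1,\dots,y_k)\in(\omega^\omega)^k$ have the following property: for all $a_1,\dots,a_k\in\omega$ there is an $s$ such that each $y_j$ is constantly $a_j$ on $I_s$. By (F3) and (F2), there is an $x\in E\cap X_k$ for which the reals $c_z$, $z\in F_x$, have this property. So for some $s$ we have $c_z(l)=e_z(n)$ for all $z\in F_x$ and $l\in I_s$. Then $x\notin\widehat{S_l}$ for all $l\in I_s$, contrary to $x\in E$. \qed

\medskip
For $W\subseteq Z^k$ put $i(W)=\ker\{x\in X_k:u_x\in W\}$, and write $V\leq W$ for $V\setminus W\in J^k$.

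\begin{claim}\label{dense}
For each $k$ there is a countable family $\cD_k$ of positive subsets of $Z^k$ such that, whenever $i(W)$ is non-null, $V\leq W$ for some $V\in\cD_k$.
\end{claim}

\pf{Claim \ref{dense}} For a countable family $\cD$ of positive sets, let $E_\cD$ be the essential union of the sets $i(W)$ for which no $V\in\cD$ satisfies $V\leq W$. It decreases as $\cD$ grows. Choose $\cD_k$ minimizing its measure, and put $E=E_{\cD_k}$. Then $E$ is almost contained in every $E_\cD$. We must show that $E$ is null. Let
\[
\nu(W)=\mu^*\{x\in E\cap X_k:u_x\in W\}.
\]
This function is countably subadditive, and it vanishes on $J^k$ by (F2).

We first show that each positive $V_0$ has positive subsets with arbitrarily small $\nu$. Put $R_0=E$. Given a positive $V_l$ and a measurable $R_l$, choose $W_l$ with $V_l\not\leq W_l$ so that $\mu(i(W_l)\cap R_l)$ is at least half the supremum of its possible values. Put
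\[
V_{l+1}=V_l\setminus W_l,\qquad R_{l+1}=R_l\setminus i(W_l).
\]
Then $V_{l+1}$ is positive, and $\nu(V_l)\leq\mu(R_l)$ for all $l$. Suppose $R=\bigcap_lR_l$ is non-null. It is almost contained in $E_\cD$ for $\cD=\{V_l:l<\omega\}$. So there is a $W$ with $\mu(i(W)\cap R)>0$ and $V_l\not\leq W$ for all $l$. This $W$ was available at every step. Hence the disjoint sets $R_l\setminus R_{l+1}$ have measures bounded away from zero, which is impossible. Thus $\nu(V_l)\to0$.

By (F1), for each $n$ we can therefore partition $Z^k$ into sets $V_{n,a}$, $a<\omega$, with $\nu(V_{n,a})<2^{-n}$. For $y\in\omega^\omega$ the set $N_y=\limsup_nV_{n,y(n)}$ has $\nu(N_y)=0$. Each $u\in Z^k$ determines the real sending $n$ to the $a$ with $u\in V_{n,a}$. So, by Claim \ref{small}, the sets $N_y$, $y\in\cY$, cover $Z^k$. Since $|\cY|<\kappa$, (F1) shows that countably many of them cover $Z^k$ modulo $J^k$. Hence $\mu(E)=\nu(Z^k)=0$. \qed

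\medskip
Say that $S\subseteq Z$ \emph{pierces} $W\subseteq Z^k$ if $W\cap(Z\setminus S)^k\in J^k$. If $S$ is positive, then $\ker(\widehat S)\cap X_k$ is non-null for some $k$. Applying Claim \ref{dense} to $Z^k\setminus(Z\setminus S)^k$, we see that
\begin{equation}\label{pierce}
\text{every positive $S\subseteq Z$ pierces a member of the countable family }\textstyle\bigcup_k\cD_k.
\end{equation}
In case (i) this says that $\cD_1$ is dense in $\cP(Z)/J$, and we are done. From now on assume (ii).

A \emph{box} is a set $S_1\times\dots\times S_k\subseteq Z^k$. It is positive iff all its sides are positive. A family of boxes is \emph{predense} if every positive box has positive intersection with one of its members.

\begin{claim}\label{boxes}
A countable predense family of boxes covers $Z^k$ modulo $J^k$.
\end{claim}

\pf{Claim \ref{boxes}} This is clear for $k=1$. Assume it for $k$, and let $\{B_n\times Q_n:n<\omega\}$ be predense, where $B_n\subseteq Z^k$ and $Q_n\subseteq Z$. For $u\in Z^k$ and $T\subseteq\omega$ put
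\[
T(u)=\{n:u\in B_n\},\qquad P_T=Z\setminus\bigcup_{n\in T}Q_n.
\]
If the claim fails, then $P_{T(u)}$ is positive for a positive set of $u$. By \eqref{pierce}, there are a positive $Y\subseteq Z^k$ and a positive $W\subseteq Z^r$, for some $r$, such that $P_{T(u)}$ pierces $W$ for all $u\in Y$.

Identify $\cP(\omega)$ with the Cantor space. After removing a member of $J^k$ from $Y$, we may assume that $\{u\in Y:T(u)\in U\}$ is empty or positive for every open $U$. Let $K=\{T(u):u\in Y\}$. For $z\in Z$ the set $C_z=\{T:z\in P_T\}$ is closed. Call a finite set $a\subseteq Z$ \emph{good} if $K\subseteq\bigcup_{z\in a}C_z$.

For every $N\in J$ there is a good set of size at most $r$ disjoint from $N$. Indeed, take a countable dense $K_0\subseteq K$. As $W$ is positive, it contains a tuple that has no entry in $N$ and has an entry in $P_T$ for each $T\in K_0$. Its entries form a good set, because the sets $C_z$ are closed.

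Let $s$ be least such that every $N\in J$ is disjoint from a good set of size at most $s$. Then $s\geq1$, since $K$ is nonempty. Fix $N_0\in J$ that is disjoint from no good set of size less than $s$. The largest elements of the good $s$-element subsets of $Z\setminus N_0$ form a positive set, since otherwise we could add that set to $N_0$. By normality, there are a set $a\subseteq Z\setminus N_0$ of size $s-1$ and a positive set $Q$ such that $a\cup\{z\}$ is good for all $z\in Q$.

Since $a$ is not good, $U=K\setminus\bigcup_{z\in a}C_z$ is a nonempty relatively open subset of $K$. Also $U\subseteq C_z$ for all $z\in Q$. Hence $\{u\in Y:T(u)\in U\}$ is positive, and each of its members $u$ satisfies $Q\subseteq P_{T(u)}$. Such a $u$ lies in no $B_n$ with $Q_n\cap Q\neq\emptyset$. But these $B_n$ form a predense family in $Z^k$. This contradicts the induction hypothesis. \qed

\medskip
Finally, fix $W\in\cD_k$. We show that there are positive sets $D_1,\dots,D_k\subseteq Z$ such that every $S$ piercing $W$ contains some $D_j$ modulo $J$. Otherwise the boxes $(Z\setminus S)^k$, for $S$ piercing $W$, form a predense family. Take a maximal family of positive boxes, each contained in one of these, whose pairwise intersections are in $J^k$. It is predense by maximality and countable by (F1). So it covers $Z^k$ modulo $J^k$, by Claim \ref{boxes}. But each of its members meets the positive set $W$ in a member of $J^k$, a contradiction.

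By \eqref{pierce}, the sets $D_j$ obtained from all $W\in\bigcup_k\cD_k$ form a countable dense subset of $\cP(Z)/J$. This completes the proof of Theorem \ref{core}. \qed

\section{The main result}

\begin{thm}\label{main}
Let $\mu$ be a measure on $X$ for which points are null, and let $G$ be a graph of countable coloring number on $X$. Then $G$ has an independent set that is full in $X$, provided that one of the following holds:
\begin{enumerate}
\item[(a)] there is no real-valued measurable cardinal $\leq|X|$;
\item[(b)] $|X|\leq\fc$ and $\mu$ is separable;
\item[(c)] the components of $G$ are countable, and $\mu$ is not total on any non-null set.
\end{enumerate}
\end{thm}

Case (b) includes Lebesgue outer measure on an arbitrary subset of $\mathbb{R}^n$.

\pf{Theorem \ref{main}} Write $G[B]$ for the union of $B$ and the set of all neighbors of points of $B$. We start with a single non-null independent set.

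\begin{lem}\label{one}
Let $A\subseteq X$ be non-null and let $\cA$ be a countable family of subsets of $X$. Then there is a non-null independent $B\subseteq A$ such that $C\setminus G[B]$ is full in $C$ for every $C\in\cA$.
\end{lem}

\pf{Lemma \ref{one}} Assume (c). Let $Z$ be the set of components, let $f(x)$ be the component of $x$, and put $F_x=\{f(x)\}$. We check that there is no tame selector.

Every non-null set $Y$ has a subset $Y'$ that is not relatively measurable. Then $E=\env(Y')\cap\env(Y\setminus Y')$ is non-null, and $Y'$ splits $Y\cap E$ into two full subsets. By exhaustion $Y$ splits into two full subsets, and so into infinitely many, say $Y_l$, $l<\omega$. If there were a tame selector, then $f$ would be tame and injective on some non-null $Y$, because its fibers are countable. The sets $f[\bigcup_{l\geq n}Y_l]$ show that this is impossible.

Apply Theorem \ref{avoid}(c) to $\cA$ and $J=\{S\subseteq Z:A\cap f^{-1}[S]\text{ is null}\}$, obtaining $S$. Let $B$ be a non-null subset of $A\cap f^{-1}[S]$ on which $f$ is injective. Then $B$ is independent and $G[B]\subseteq\widehat S$.

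Now assume (a) or (b). Fix a well-ordering of $X$ in which each point has finitely many earlier neighbors. Let $F_x$ consist of $x$ and its earlier neighbors. Apply Theorem \ref{avoid} to $\cA$ and $J=\{S\subseteq X:A\cap S\text{ is null}\}$, obtaining $S_0$. Put $\cA_0=\{C\setminus\widehat{S_0}:C\in\cA\}$. Coloring greedily along the well-ordering shows that $G$ is countably chromatic. So there is a non-null independent $B_0\subseteq A\cap S_0$ whose points all have the same number $k$ of earlier neighbors. Call these $f_1(x),\dots,f_k(x)$.

For $j=1,\dots,k$ in turn, we find $S_j\subseteq X$ such that
\begin{itemize}
\item $B_j=B_{j-1}\cap f_j^{-1}[S_j]$ is non-null, and
\item $C\setminus S_j$ is full in $C$ for every $C\in\cA_{j-1}$,
\end{itemize}
and we put $\cA_j=\{C\setminus S_j:C\in\cA_{j-1}\}$. If $f_j$ is constant on a non-null subset of $B_{j-1}$, a singleton will do for $S_j$. Otherwise apply Theorem \ref{avoid} to the family $\langle\{x\}:x\in X\rangle$ and the ideal $\{S:B_{j-1}\cap f_j^{-1}[S]\text{ is null}\}$.

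Let $B=B_k$. The points of $B$ and their later neighbors lie in $\widehat{S_0}$, where the hat refers to the original family $F$. Their earlier neighbors lie in $S_1\cup\dots\cup S_k$. So $B$ is as required. \qed

\begin{claim}\label{almost}
Let $R$ be full in $X$ and let $\eps>0$. Then there is an independent $Y\subseteq R$ such that $\mu^*(Y)>\mu(X)-\eps$ and $R\setminus G[Y]$ is full in $X$.
\end{claim}

\pf{Claim \ref{almost}} We choose sets $B_\alpha$ for as long as $A_\alpha=R\setminus\bigcup_{\beta<\alpha}\env(B_\beta)$ is non-null. Obtain $B_\alpha$ from Lemma \ref{one}, applied to $A_\alpha$ and the countable family of all sets
\[
C\setminus\bigcup_{\beta\in a}G[B_\beta],\qquad C\in\{R\}\cup\{B_\beta:\beta<\alpha\},\quad a\subseteq\alpha\text{ finite}.
\]
The envelopes of the $B_\alpha$ are non-null and almost disjoint. So the process stops at a countable stage, and then these envelopes cover almost all of $X$. Choose $\alpha_1<\dots<\alpha_r$ whose envelopes cover $X$ up to measure less than $\eps$, and put
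\[
Y=\bigcup_{j\leq r}\Big(B_{\alpha_j}\setminus\bigcup_{l>j}G[B_{\alpha_l}]\Big).
\]
This set is independent. Removing the sets $G[B_{\alpha_l}]$ one at a time, in increasing order, we see that the $j$th term is full in $B_{\alpha_j}$. In the same way $R\setminus\bigcup_lG[B_{\alpha_l}]$ is full in $R$, and it is contained in $R\setminus G[Y]$. \qed

\medskip
Put $R_0=X$. Given $R_n$, take $Y_n\subseteq R_n$ from Claim \ref{almost} with $\eps=2^{-n}$, and let $R_{n+1}=R_n\setminus G[Y_n]$. Then $\bigcup_nY_n$ is independent and full in $X$. This proves Theorem \ref{main}. \qed

\medskip
We turn to Ulam's problem. A measure \emph{measures} a set if the set belongs to the domain of its completion.

\begin{thm}\label{ulam}
For $n<\omega$ let $\mu_n$ be a measure on a set $A_n$ that is not total on any non-null set. Then there are pairwise disjoint sets $B_n\subseteq A_n$ such that $B_n$ is full in $A_n$ for $\mu_n$.

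Consequently, if countably many nonzero measures on a set $Z$ together measure every subset of $Z$, then one of them is total on a non-null set.
\end{thm}

\pf{Theorem \ref{ulam}} Scale the measures so that their total masses are summable, and give $X=\bigcup_n\{n\}\times A_n$ the measure that is $\mu_n$ on the $n$th part. It is not total on any non-null set, and in particular points are null. Join two distinct points when they have the same second coordinate. The components are countable, so Theorem \ref{main}(c) gives a full independent set. Its sections are the required $B_n$.

For the second statement, suppose none of the measures is total on a non-null set. List each of them twice and apply the first statement. Let $S$ be the union of the sets assigned to the first copies. Both $S$ and $Z\setminus S$ are full in $Z$ for each of the measures, so none of them measures $S$. \qed

\begin{cor}\label{equiv}
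For an infinite cardinal $\lambda$ the following are equivalent.
\begin{enumerate}
\item[(1)] There is no real-valued measurable cardinal $\leq\lambda$.
\item[(2)] No countable family of nonzero measures on $\lambda$, each vanishing on points, measures every subset of $\lambda$.
\item[(3)] For every measure vanishing on points on a set of size at most $\lambda$, every graph of countable coloring number on that set has a full independent set.
\end{enumerate}
For $\lambda=\fc$ they are also equivalent to:
\begin{enumerate}
\item[(4)] For every measure vanishing on points on a set $X\subseteq\mathbb{R}^2$, some full subset of $X$ has no two distinct points at rational distance.
\end{enumerate}
For separable measures, (4) is a theorem of ZFC.
\end{cor}

\pf{Corollary \ref{equiv}} Under (1), a measure vanishing on points of $\lambda$ is not total on any non-null set. So Theorem \ref{ulam} gives (2), and Theorem \ref{main}(a) gives (3).

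Two distinct points of the plane have only countably many common neighbors in the rational distance graph. A graph without a copy of $K_{2,\aleph_1}$ has countable coloring number, by a theorem of Erd\H{o}s and Hajnal \cite{EH}. Hence (3) for $\lambda=\fc$ implies (4), and Theorem \ref{main}(b) gives the last statement.

If (1) fails, there is a probability measure on $\cP(\lambda)$ vanishing on points, so (2) fails. Take two copies of this space and join corresponding points. An independent set then has at most half the total measure, so (3) fails. For $\lambda=\fc$, place the copies on the segments $[0,1)$ and $[1,2)$, with corresponding points at distance $1$. Then (4) fails too. \qed

\medskip
The word ``countable'' in (2) cannot be replaced by ``of size $\aleph_1$''. Woodin showed, relative to large cardinals, that CH is consistent with an $\aleph_1$-dense $\sigma$-ideal on $\omega_1$ containing the singletons (see \cite{Fo}). In that model $\aleph_1$ two-valued measures measure all sets of reals, although there is no real-valued measurable cardinal $\leq\fc$.

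\end{document}
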